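# The sharp range of space-time and maximal estimates for the Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we determine the exponents for which $e^{it\Delta}$ maps $\dot H^s(\mathbb R^n)$ into $L^p_xL^r_t$, apart from one endpoint value of $p$. The result includes Planchon's critical line. We also show that the lower bounds of Du, Kim, Wang and Zhang for the Schrödinger maximal function are sharp for every $p\ge2$.

## 1. Introduction

We study the estimate
$$\|e^{it\Delta}f\|_{L^p_x(\mathbb R^n;L^r_t(\mathbb R))}\lesssim\|f\|_{\dot H^s},\qquad s=\frac n2-\frac np-\frac2r,\quad 2\le p,r<\infty. \tag{1.1}$$
Knapp's example gives the necessary condition
$$\frac{n+1}p+\frac1r\le\frac n2. \tag{1.2}$$
Equality in (1.2) defines the *critical line*. Planchon [P] conjectured that (1.2) is sufficient. This is true for $n=1$ [KPV] and $n=2$ [LMY].

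A closely related problem is the maximal estimate
$$\Big\|\sup_{0<t\le R}|e^{it\Delta}f|\Big\|_{L^p(B(0,R))}\lesssim R^{\sigma}\|f\|_2,\qquad \operatorname{supp}\hat f\subset B(0,1). \tag{1.3}$$
From now on $n\ge3$. Put
$$\sigma_k(p)=\frac{k}{2(k+1)}-\frac{n+k}2\Big(\frac12-\frac1p\Big),\qquad \kappa_n=\min_{1\le k\le n}\Big(n-1+k+\frac nk\Big),\qquad p_*=2+\frac4{\kappa_n},$$
where $k$ is an integer.

### Previous results

Du, Kim, Wang and Zhang [DKWZ] showed, using data with frequencies $|\xi|\sim1$, that (1.3) requires $\sigma\ge\sigma_k(p)$ for $1\le k\le n$. By Bernstein's inequality in $t$, (1.1) therefore requires $p\ge p_*$, as noted in [L].

Du and Zhang [DZ] found the sharp exponent in (1.3) for $p=2$. Cao, Miao and Wang [CMW] proved (1.3) for all $\sigma>0$ when $p\ge\tilde q_n=2+4/(n+\sum_{j\le n}1/j)$. Du and Li [DL] lowered $\tilde q_n$ to an explicit exponent $q_n>p_*$.

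On the critical line, Lee, Rogers and Vargas [LRV] proved (1.1) for $p>2(n+3)/(n+1)$. Li, Miao and Yu [LMY] proved it for $p>\Psi_n(\tilde q_n)$, where
$$\Psi_n(q)=\frac{2(n+1)((n+2)q-2(n+3))}{n(n+1)q-2(n^2+2n-1)}.$$
The best previous range is $p>\Psi_n(q_n)$, due to Chen and Tang [CT] and to Lin [L].

| $n$ | $\Psi_n(\tilde q_n)$ [LMY] | $\Psi_n(q_n)$ [CT, L] | $q_n$ [DL], for (1.3) | $p_*$ |
|---|---|---|---|---|
| 3 | 2.884 | 2.791 | 2.743 | 2.727 |
| 4 | 2.720 | 2.662 | 2.596 | 2.571 |
| 5 | 2.611 | 2.572 | 2.500 | 2.471 |
| 10 | 2.350 | 2.341 | 2.287 | 2.261 |

Written as $2+4/\kappa$, these earlier exponents have $\kappa=n+O(\log n)$, whereas $\kappa_n=n+2\sqrt n+O(1)$.

### New results

**Theorem 1.** *Let $2\le p,r<\infty$ and $p\ne p_*$. Then (1.1) holds if and only if (1.2) holds and $p>p_*$.*

**Theorem 2.** *For $2\le p<\infty$, (1.3) holds for every $\sigma>\max\{0,\sigma_1(p),\dots,\sigma_n(p)\}$. If $p>p_*$, it holds with $\sigma=0$, with the norm taken over $\mathbb R^n$ and the supremum over $t\in\mathbb R$.*

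By [DKWZ], the threshold in Theorem 2 is sharp for every $p$. We do not decide (1.1) at $p=p_*$.

It is convenient to rescale time and write
$$Uf(x,t)=U(t)f(x)=\int e^{2\pi i(x\cdot\xi-t|\xi|^2/2)}\hat f(\xi)\,d\xi.$$
Both theorems follow from a weighted estimate. Its ball condition is of the kind considered in [DLWZ].

**Theorem 3.** *Let $\beta,c\ge0$ satisfy*
$$g(k):=k^2-(c+1)k+n+\beta\ge0\qquad(k=0,1,\dots,n+1).$$
*Put $\kappa=n+\beta+c$ and $p=2+4/\kappa$. Let $R,\Gamma\ge1$. Let $X$ be a $1$-separated subset of a ball of radius $R$ in $\mathbb R^{n+1}$, with $\#(X\cap B(z,\rho))\le\Gamma\rho^n$ for all $z$ and $1\le\rho\le R^{1/2}$. Then, for $\varepsilon>0$ and $\operatorname{supp}\hat f\subset B(0,1)$,*
$$\sum_{z\in X}|Uf(z)|^p\le C_\varepsilon R^\varepsilon(R^\beta\Gamma^{2c})^{1/\kappa}\|f\|_2^p.$$

### Method

We follow a random chain of wave packets through many scales. Where the frequencies lie near $m$-planes, we use lower-dimensional decoupling, as in [DZ] and in the refined estimates of [DGL, GIOW]. Where they do not, the packets cannot be tangent to a variety of dimension $m+1$. We exploit this with Guth's polynomial partitioning and transverse equidistribution [G], organized as a descent in the manner of Hickman and Rogers [HR].

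The new point is that both gains are collected at all scales and for all $m$ at once. The descent switches, at an optimally chosen scale, from wave packets to segments of a fixed tube. Entropy does the bookkeeping.

## 2. Families of wave packets

### Reduction to exponents

Suppose Theorem 3 fails for some $\varepsilon$. Then there is a sequence of counterexamples with $R\to\infty$, $\|f\|_2=1$, $\Gamma\lesssim R$ and $X\subset\mathbb R^n\times[0,2R]$. Fix a large integer $N$ and put $K=\lceil(3R)^{1/N}\rceil$.

We pass to subsequences freely. The symbol $o(1)$ refers to $K\to\infty$ with $N$ fixed. **In inequalities between exponents, $O(1)$ is independent of $N$.** We also fix a small $\eta>0$ depending only on $n$.

Take $\hat\phi\in C_c^\infty((-1,1)^n)$ with $\sum_{k\in\mathbb Z^n}|\hat\phi(\xi-k)|^2=2^{-n}$. A *packet of level $i$*, $0\le i\le N$, is a triple
$$P=(x_P,t_P,\xi_P)\in\tfrac12K^{i/2}\mathbb Z^n\times(K^i\mathbb Z\cap[0,K^N))\times K^{-i/2}\mathbb Z^n.$$
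Put $I_P=[t_P,t_P+K^i)$ and $\ell_P(t)=x_P+(t-t_P)\xi_P$. Define $\phi_P$ by
$$U(t_P)\phi_P(x)=K^{-ni/4}e^{2\pi i\xi_P\cdot(x-x_P)}\phi(K^{-i/2}(x-x_P)).$$
The packets with a given $I_P$ form a Parseval frame of $L^2(\mathbb R^n)$. For $t\in I_P$ and every $A$,
$$|U(t)\phi_P(x)|\le C_AK^{-ni/4}(1+K^{-i/2}|x-\ell_P(t)|)^{-A}. \tag{2.1}$$

Expand $Uf(x,t)$ in the level-$0$ frame at time $\lfloor t\rfloor$. Only packets with $|\xi_P|\lesssim1$ occur. By (2.1), Minkowski's inequality and dyadic pigeonholing, we obtain a set $S_0$ of such packets with the following properties. Its centres $(x_P,t_P)$ satisfy the ball condition with constant $C\Gamma$. Moreover
$$\#S_0=K^{s_0+o(1)},\qquad|\langle f,\phi_P\rangle|^2=K^{\mu_0+o(1)}\ \ (P\in S_0),\qquad\Gamma=K^{\gamma+o(1)},$$
where $s_0\le(n+1)N$ and $s_0+p\mu_0/2\ge\varepsilon N+(\beta N+2c\gamma)/\kappa$. For large $N$ this contradicts the following inequality, which we prove in §§2–6:
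$$\kappa(s_0+\mu_0)+2\mu_0\le\beta N+2c\gamma+O(1). \tag{2.2}$$

### Parents, blocks and families

Let $P'$ have level $i-1$. Its *cell* is $(I_{P'},\xi_{P'},\square)$, where $\square$ is the lattice cube of side $K^{i/2}$ containing $x_{P'}$. A packet $P$ of level $i$ is a *parent* of $P'$ if
$$I_{P'}\subset I_P,\qquad|\xi_P-\xi_{P'}|_\infty\le2K^{-(i-1)/2},\qquad\operatorname{dist}(\ell_P(t_{P'}),\square)\le\Lambda K^{i/2}.$$
This depends on $P'$ only through its cell. We choose $\Lambda=K^{o(1)}$ with the exponent tending to zero so slowly that the tails in (2.1) beyond $\Lambda$ widths are $O(K^{-A})$ for every $A$. Then the sum of $|\langle\phi_P,\phi_{P'}\rangle|$ over non-parents with $I_P\supset I_{P'}$ is negligible.

Partition the packets of level $i\ge1$ into *blocks* according to three data: the interval $I_P$, the lattice cube of side $K^{-(i-1)/2}$ containing $\xi_P$, and the lattice cube of side $K^{(i+1)/2}$ containing $x_P$. Call $P$ a *relative* of $P'$ if the block of $P$ contains a parent of $P'$.

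A *family* consists of sets $S_i$ of level-$i$ packets, $0\le i\le N$, and coefficients $a_P$ on $S_1,\dots,S_N$. We require $\#S_i=K^{s_i+o(1)}$, $|a_P|^2=K^{\mu_i+o(1)}$ on $S_i$, $s_N+\mu_N\le0$, and
$$\Big|\sum_{P\in S_i\text{ parent of }P'}a_P\langle\phi_P,\phi_{P'}\rangle\Big|^2\ge K^{\mu_{i-1}-o(1)}\qquad(P'\in S_{i-1}). \tag{2.3}$$
Here $S_0$ is a subset of the original set, with the same $s_0$ and $\mu_0$.

Families exist. Start with the level-$N$ coefficients of $f$. Discard those below $K^{-C_N}$, for a large $C_N$, and split the rest into dyadic classes by size. Apply to each class the matrix $\langle\phi_P,\phi_{P'}\rangle$ restricted to parents, and repeat at each lower level. Up to an error much smaller than $K^{\mu_0/2}$, the level-$0$ coefficients of $f$ become a sum of $K^{o(1)}$ terms. One term has size at least $K^{\mu_0/2-o(1)}$ on a fraction $K^{-o(1)}$ of $S_0$. The classes producing that term form a family.

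**Colouring principle.** *If $S_i$ is coloured with $K^{o(1)}$ colours, there is a subfamily in which $S_i$ is replaced by one full colour class and $S_{i+1},\dots,S_N$ are unchanged.*

Indeed, give each $P'\in S_{i-1}$ the colour that contributes most to (2.3). Continue downwards, and select the most frequent colour in $S_0$.

Fix a finite partition of the subspaces of $\mathbb R^n$ into *types*, so that the orthogonal projections onto two subspaces of the same type differ by at most $\eta$ in norm.

**Lemma 2.1.** *There is a family with the following properties for $1\le i\le N$.*

(a) *For each of the relations "parent" and "relative" there is an $M$ such that every $P'\in S_{i-1}$ is related to $K^{M+o(1)}$ elements of $S_i$, and every $P\in S_i$ is related to at most $K^{M+s_{i-1}-s_i+2/N+o(1)}$ elements of $S_{i-1}$.*

(b) *The relatives in $S_i$ of any $P'\in S_{i-1}$ form one cluster, that is, a nonempty intersection of $S_i$ with a block.*

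(c) *There is $\delta_i\ge0$ such that each cluster has at most $K^{\delta_i+o(1)}$ frequencies, each carried by at most a fraction $K^{-\delta_i+o(1)}$ of the cluster.*

(d) *Each cluster has an associated subspace $V$, whose type depends only on $i$. The projection of its frequencies onto $V$ has diameter at most $K^{-i/2+o(1)}$. If a slab $\{|u\cdot\xi-\tau|\le K^{-i/2}\log K\}$ with $|u|=1$ contains the frequencies of a fraction at least $e^{-\sqrt{\log K}}$ of the cluster, then $\operatorname{dist}(u,V)\le\eta$.*

*Proof.* Consider the exponents $s_i$, together with the exponents of the maximal numbers of parents and of relatives in $S_i$ of an element of $S_{i-1}$. They are nonnegative and do not increase in subfamilies. Choose a family for which their sum is within $1/N$ of its infimum over all families. In what follows each can drop by at most $1/N$.

For each $i$ and each relation, colour $P\in S_i$ by the dyadic size of the number of related elements of $S_{i-1}$, with zero as an extra colour. The colouring principle and double counting give the second assertion of (a). It persists in subfamilies.

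Next we treat $i=N,N-1,\dots,0$ in turn, so that a completed level is never changed. If $i<N$, colour $S_i$ by the dyadic numbers of parents and relatives in $S_{i+1}$. This gives the first assertion of (a). If $i\ge1$, colour the blocks by their lattice indices modulo a large constant. This gives (b), since the blocks containing parents of a given packet have indices within $O(1)$ of each other.

From any nonempty subset of a block we can extract a fraction $K^{-o(1)}$ as follows. First retain frequencies of a single dyadic multiplicity, losing a logarithmic factor, and put $V=\{0\}$. If a slab violates the last assertion of (d), restrict to that slab and add its normal to $V$. This can happen at most $n$ times. Each new normal is at distance more than $\eta$ from the previous span, so the diameter bound in (d) holds at the end. The restrictions lose only a factor $K^{o(1)}$, so (c) also holds.

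Repeated extraction splits each cluster into $K^{o(1)}$ such pieces. Colour each piece by its index, its dyadic number of frequencies and its type, and apply the colouring principle. ∎

Fix this family. Write $\Delta b_i=b_i-b_{i-1}$ for any sequence, and define
$$\alpha_i=s_i+\mu_i,\qquad\lambda_i=\alpha_0-\alpha_i,\qquad\zeta_i=i-\lambda_i.$$
Thus $K^{\alpha_i}$ is the total mass at level $i$. Let $m_0=0$, and let $m_i$ be the largest codimension of the subspaces $V$ at levels $1,\dots,i$. Put
$$F_i=\sum_{1\le l\le i}m_l\,\Delta\zeta_l.$$

**Lemma 2.2.** *We have $\Delta\zeta_i\ge0$ and*
$$\mu_i+\sum_{1\le l\le i}\delta_l\ge\mu_0+\tfrac12(ni-F_i). \tag{2.4}$$

*Proof.* We use the Bourgain–Demeter theorem [BD]. If the $G_\theta$ have Fourier supports in the $K^{-1}$-neighbourhoods of disjoint $K^{-1/2}$-caps of the truncated paraboloid in $\mathbb R^{m+1}$, and $2\le q\le2(m+2)/m$, then $\|\sum G_\theta\|_q\le K^{o(1)}(\sum\|G_\theta\|_q^2)^{1/2}$.

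Fix a cluster of level $i$, put $m=m_i$, and let $v=\sum a_P\phi_P$, summed over the cluster. Write $v=\sum_\xi v_\xi$ according to frequency. Rescaling, translation and a Galilean transformation reduce us to $i=1$, the time interval $[0,K)$, and bounded frequencies within $K^{-1/2+o(1)}$ of an $m$-dimensional linear subspace.

Let $\chi$ be a Schwartz function with compact Fourier support and $|\chi|\ge1$ on $[0,1]$. Write $\chi_K=\chi(t/K)$. Sum over the $P'\in S_{i-1}$ attached to this cluster. For finite $q$ in the above range,
$$\begin{aligned}\sum_{P'}|\langle v,\phi_{P'}\rangle|^q&\lesssim\|\chi_KUv\|_q^q\le K^{o(1)}\Big(\sum_\xi\|\chi_KUv_\xi\|_q^2\Big)^{q/2}\\&\le K^{(q/2-1)\delta_i+(n+2)/2-nq/4+o(1)}\sum_P|a_P|^q.\end{aligned}$$
The first inequality is sampling of a band-limited function. For the second, freeze the $n-m$ normal spatial variables, apply decoupling, and use Minkowski's inequality; the normal frequencies contribute at most $K^{-1+o(1)}$ to $|\xi|^2$. The third follows from Hölder's inequality and the rapid decay of parallel packets.

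Summing over clusters and using (2.3) gives
$$(q/2-1)(\mu_{i-1}-\mu_i-\delta_i+n/2)\le1-\Delta\lambda_i=\Delta\zeta_i.$$
The choice $q=2$ gives $\Delta\zeta_i\ge0$. If $m\ge1$, the choice $q=2(m+2)/m$ gives
$$\mu_{i-1}-\mu_i-\delta_i+n/2\le\tfrac12m_i\Delta\zeta_i.$$
If $m=0$, there are only $K^{o(1)}$ frequencies, so decoupling is trivial for every $q$. Letting $q\to\infty$ gives the same inequality. Summing over levels proves (2.4). ∎

## 3. A random chain

Choose integers
$$Y\text{ maximizing }\lambda_i\text{ on }[0,N],\qquad y\text{ maximizing }\lambda_i-F_i\text{ on }[0,Y]. \tag{3.1}$$
Call a level $i\ge1$ *wide* if $i\le y$, or if it is the lowest level of its type. Only $O(1)$ wide levels exceed $y$.

Choose $P_0$ uniformly from $S_0$. Given the past, choose $P_i$ uniformly among the relatives of $P_{i-1}$ in $S_i$ if $i$ is wide, and among its parents in $S_i$ otherwise. Write
$$z=(x_{P_0},t_{P_0}),\qquad I_i=I_{P_i},\qquad\xi_i=\xi_{P_i}.$$
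Each $I_i$ is a function of $P_0$. Summing the displacements along the chain gives
$$|\xi_j-\xi_i|\lesssim K^{-i/2}\ \ (j\ge i),\qquad|x_{P_0}-\ell_{P_i}(t_{P_0})|\lesssim\begin{cases}K^{(i+1)/2}&\text{always},\\K^{i/2+o(1)}&i\text{ not wide}.\end{cases} \tag{3.2}$$

### Entropy conventions

We work on an event $\Omega$ with $\mathbb P(\Omega)\ge(\log K)^{-C_N}$. It will be shrunk a number of times that is independent of $K$. All our random variables take at most $K^{C_N}$ values.

Call $W$ *regular*, with exponent $h(W)$, if it takes at most $K^{h(W)+o(1)}$ values on $\Omega$ and $\mathbb P(\Omega\cap\{W=w\})\le K^{-h(W)+o(1)}$ for all $w$. Dyadic pigeonholing makes any variable regular. Regularity and the value of $h(W)$ survive all later shrinking. Whenever we introduce a variable, we make all tuples of the variables introduced so far regular.

The number $h(W)$ is the limit of the Shannon entropy of $W$ under $\mathbb P(\cdot\mid\Omega)$, divided by $\log K$. Hence $h$ and $h(W\mid W')=h(W,W')-h(W')$ obey the usual entropy inequalities. Moreover,
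$$\mathbb P(W=w\mid W')\le K^{-s+o(1)}\text{ always}\quad\Longrightarrow\quad h(W\mid W')\ge s. \tag{3.3}$$
This follows from the chain rule for relative entropy, because the relative entropy of $\mathbb P(\cdot\mid\Omega)$ with respect to $\mathbb P$ is $-\log\mathbb P(\Omega)=o(\log K)$.

Lemma 2.1(a) gives $\mathbb P(P_i=P)\le K^{-s_i+2i/N+o(1)}$ by induction. Therefore
$$\alpha_i-2\le h(P_i)+\mu_i\le\alpha_i. \tag{3.4}$$

**Lemma 3.1 (orthogonality).** *If $W$ is a function of $P_0$ that determines $I_{i-1}$, then*
$$h(P_{i-1}\mid W)+\mu_{i-1}\le h(P_i\mid W)+\mu_i.$$

*Proof.* Let $B$ be the cluster of $P_i$ if $i$ is wide, and the cell of $P_{i-1}$ otherwise. In both cases $B$ is a function of $P_{i-1}$, and $h(B\mid P_i,I_{i-1})=0$. Given the past, $P_i$ is uniform on a set $S(B)$ of size $K^{M+o(1)}$. This set depends only on $B$ and contains all parents of $P_{i-1}$ in $S_i$. By (3.3),
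$$h(P_i\mid W)=h(B\mid W)+M,\qquad h(P_{i-1}\mid W)=h(B\mid W)+h(P_{i-1}\mid B,W). \tag{3.5}$$

The function $v_B=\sum_{P\in S(B)}a_P\phi_P$ satisfies $\|v_B\|_2^2\le K^{M+\mu_i+o(1)}$. Every possible value $P'$ of $P_{i-1}$ satisfies $|\langle v_B,\phi_{P'}\rangle|^2\ge K^{\mu_{i-1}-o(1)}$. Once $W$ is fixed, these $\phi_{P'}$ belong to one Parseval frame. Hence $h(P_{i-1}\mid B,W)\le M+\mu_i-\mu_{i-1}$. ∎

Put $\gamma'=\gamma+n$ and $H_l=h(I_l\mid P_y)$ for $l\le y$. The sequence $H_l$ is nonincreasing and $H_y=0$.

**Lemma 3.2.** *For $0\le j\le y$ and $y/2\le l\le y$,*
$$h(P_j\mid P_0)+\mu_j\ge\mu_0+\tfrac12(nj-F_j), \tag{3.6}$$
$$\lambda_j\le F_j+\zeta_j+2\gamma', \tag{3.7}$$
$$2H_l\ge2\lambda_y-F_y-2\gamma'-(2l-y), \tag{3.8}$$
$$H_l\ge\lambda_y-\lambda_l-2. \tag{3.9}$$

*Proof.* Levels $1,\dots,j$ are wide. By Lemma 2.1(c), given $P_0$, each value of $(\xi_1,\dots,\xi_j)$ has probability at most $K^{-\delta_1-\dots-\delta_j+o(1)}$. By (3.2), $P_j$ determines this tuple up to $C_N$ choices. Thus (3.3) and (2.4) give (3.6).

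Let $j/2\le l\le j$. Given $(P_j,I_l)$, the point $z$ lies in a union of $O(K^{l-j/2+n/2})$ balls of radius $K^{j/2}$, by (3.2). The ball condition gives
$$h(P_0\mid P_j,I_l)\le l-j/2+nj/2+\gamma'.$$
Combining this with (3.6) and $h(P_0)=s_0$, we get
$$h(P_j,I_l)+\mu_j\ge\alpha_0-F_j/2-\gamma'-(l-j/2).$$
By (3.4), the case $l=j$ gives (3.7), and the case $j=y$ gives (3.8).

Finally, Lemma 3.1 with $W=I_l$ at levels $l+1,\dots,y$ gives $h(P_l)+\mu_l\le h(P_y,I_l)+\mu_y$. With (3.4), this is (3.9). ∎

## 4. Two semialgebraic lemmas

We use quantifier elimination, $C^1$ cell decomposition, definable choice and the monotonicity theorem, all uniformly in parameters [vdD]. In this section, "bounded" means bounded in terms of $n$ and the given degree or complexity. A *smooth point* of a semialgebraic function is a point near which it is $C^1$. Almost every point is smooth.

We also use the theorem of Kurdyka and Parusiński [KP]. There is a constant $C_0$, depending only on the ambient dimension, with the following property. Every semialgebraic family of sets has a finite semialgebraic partition such that any two points in a fibre of a piece are joined, within that fibre, by an arc of length at most $C_0$ times their distance.

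For a unit vector $e$, call a function $\Phi$ *$e$-flat* if it is semialgebraic and $\Phi-\langle e,\cdot\rangle$ is $\eta$-Lipschitz. Such a function is $2$-Lipschitz.

**Lemma 4.1.** *The zero set of a nonzero polynomial of degree at most $D$, on a Euclidean space of dimension at most $n+1$, is covered by boundedly many zero sets of flat functions of bounded complexity.*

*Proof.* Treat the coefficients as parameters. Decompose the zero set into boundedly many $C^1$ manifolds, each having a unit vector $e$ such that $|\langle e,u\rangle|\le\eta|u|/C_0$ for all tangent vectors $u$. Refine the decomposition using [KP]. Integration along arcs shows that $\langle e,\cdot\rangle$ is $\eta$-Lipschitz on each resulting piece $A$. The function
$$\Phi(x)=\langle e,x\rangle-\inf_{a\in A}\big(\langle e,a\rangle+\eta|x-a|\big)$$
is $e$-flat and vanishes on $A$. ∎

The next lemma is a version of Guth's bound on transverse intersections [G].

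**Lemma 4.2.** *Let $\Phi$ be a flat function of bounded complexity on $\mathbb R^{n+1}$. Let $\ell(t)=x_0+t\xi$ and $w,\rho>0$. There is a set $\mathcal E\subset\mathbb R$, covered by boundedly many intervals of length $\rho$, with the following property. If $t_0\notin\mathcal E$ and $|\Phi(\ell(t_0),t_0)|\le4w$, then*
$$|\nabla\Phi(x,t)\cdot(\xi,1)|\le w/\rho$$
*at every smooth point with $|t-t_0|\le\rho$ and $|x-\ell(t)|\le w$.*

*Proof.* Let $J=\{t:|\Phi(\ell(t),t)|\le4w\}$. Let $J'$ be the set of $t\in J$ for which the inequality fails at some smooth point $(\ell(t)+u(t),t)$ with $|u(t)|\le w$. Both sets are unions of boundedly many intervals and points.

Choose $u$ semialgebraically on $J'$, and put $\varphi(t)=\Phi(\ell(t)+u(t),t)$. The function $\varphi$ and the components of $u$ are $O(w)$. They are $C^1$ and monotone on each of boundedly many pieces. By the chain rule,
$$|J'|\,w/\rho\le\int_{J'}(|\varphi'|+2|u'|)\le Cw.$$
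Take $\mathcal E$ to be the closed $\rho$-neighbourhood of $J'\cup\partial J$. ∎

## 5. The descent

Put
$$\bar i=\max(i,y),\qquad Q_i=(P_{\bar i},I_i),\qquad\theta_i=K^{\bar i/2-i}=K^{-\min(i,2i-y)/2},\qquad\mathbf v=(\xi_N,1).$$
Thus $Q_i$ is a wave packet when $i\ge y$, and a segment of the tube of $P_y$ when $i<y$.

A *state at level $i$* consists of an integer $k\ge0$ and a *label* $Z$, which is a function of $P_0$. Each value of $Z$ carries orthonormal vectors $e_1,\dots,e_k\in\mathbb R^{n+1}$ and $e_j$-flat functions $\Phi_j$. We require that, on $\Omega$,
$$|\nabla\Phi_j\cdot\mathbf v|\le\theta_i\ \text{ at all smooth points within distance }1\text{ of }\{z+s\mathbf v:|s|\le K^i\}. \tag{5.1}$$
This condition is inherited by lower levels and by finer labels. Write $\Phi=(\Phi_1,\dots,\Phi_k)$.

**Lemma 5.1.** *For a state at level $i>y/2$ we have $n-k\ge m_{\min(i,2i-y)}$. If $i>y$, then after shrinking $\Omega$ the following holds for each value of $Z$ on $\Omega$. Every subspace $V$ having the type of level $i$ contains a $k$-dimensional subspace $V'$ such that*
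$$|\Phi(x+u,t)-\Phi(x,t)|\gtrsim|u|\qquad(u\in V',\ (x,t)\in\mathbb R^{n+1}). \tag{5.2}$$

*Proof.* Discard the values of $P_0$ with $\mathbb P(\Omega\mid P_0)<\mathbb P(\Omega)/2$. This loses at most half of $\Omega$. Fix a remaining value. At a common smooth point within distance $1$ of $z$, write $\nabla\Phi_j=(u_j,\tau_j)$.

These vectors are within $\eta$ of an orthonormal system. On $\Omega$ we have $|u_j\cdot\xi_N+\tau_j|\le\theta_i=o(1)$ and $|\xi_N|\lesssim1$. It follows that
$$\Big|\sum_jb_ju_j\Big|\ge c_n|b|\qquad(b\in\mathbb R^k).$$

Let $1\le l\le\min(i,2i-y)$, and let $l'\le l$ be the lowest level of the same type. By (3.2), on $\Omega$ we have $|u_j\cdot\xi_{l'}+\tau_j|\lesssim K^{-l'/2}$. For some value of $(P_1,\dots,P_{l'-1})$, the conditional probability of $\Omega$ is at least a negative power of $\log K$, and so exceeds $e^{-\sqrt{\log K}}$. Level $l'$ is wide, so $P_{l'}$ is then uniform on a full cluster. By Lemma 2.1(d), each $u_j$ is within $O(\eta)$ of every subspace $V$ of this type.

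For small $\eta$, the projections of the $u_j$ onto $V$ therefore span a $k$-dimensional subspace $V'$, on which $|(u_j\cdot u)_j|\ge c_n|u|/2$. This proves the dimension bound. For $l=i$ it also proves (5.2), since
$$|\Phi_j(x+u,t)-\Phi_j(x,t)-u_j\cdot u|\le2\eta|u|.\qquad∎$$

**Lemma 5.2 (transverse equidistribution).** *Consider a state at level $i>y$, and suppose $i-1$ is not wide. Let $G$ be the lattice cube of side $K^{(i-1)/2}$ in $\mathbb R^k$ containing $\Phi(z)$, and let $W=(Z,I_{i-1},G)$. Then $h(G\mid P_{i-1},Z)=0$ and*
$$h(P_{i-1}\mid W)+\mu_{i-1}\le h(P_i\mid W)+\mu_i-k/2.$$

*Proof.* By (5.1), Fubini's theorem and continuity, $|\Phi(z+s\mathbf v)-\Phi(z)|\lesssim\theta_i|s|$ for $|s|\le K^i$. Together with (3.2), this gives
$$|\Phi(x_{P_{i-1}},t_{P_{i-1}})-\Phi(z)|\le K^{(i-1)/2+o(1)}.$$
The first assertion follows.

Now fix $B$ and $W$, with $B$ and $v_B$ as in Lemma 3.1. This fixes $t=t_{P_{i-1}}$. For every value $P'$ of $P_{i-1}$ that can occur on $\Omega$, the function $U(t)\phi_{P'}$ is negligible outside
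$$\Sigma=\{x:\operatorname{dist}(\Phi(x,t),G)\le K^{(i-1)/2+o(1)}\}.$$

The set $S(B)$ lies in one cluster. Take $V'$ from Lemma 5.1 for the subspace of that cluster. By (5.2), $\Sigma$ meets each translate of $V'$ in a set of diameter at most $K^{(i-1)/2+o(1)}$. The restriction of $U(t)v_B$ to such a translate has Fourier support of diameter at most $K^{-i/2+o(1)}$. Bernstein's inequality on each translate gives
$$\int_\Sigma|U(t)v_B|^2\le K^{-k/2+o(1)}\|v_B\|_2^2.$$
Applying the frame identity to $1_\Sigma U(t)v_B$, we obtain $h(P_{i-1}\mid B,W)\le M+\mu_i-\mu_{i-1}-k/2$. Now use (3.5). ∎

**Proposition 5.3.** *Let $i_0=\lceil y/2\rceil$. There is a nondecreasing sequence of integers $d_i$, $i_0<i\le Y$, such that $m_{\min(i,2i-y)}\le d_i\le n$ and*
$$-2\mu_0\ge ny-F_y+\sum_{y<i\le Y}(2d_i\Delta\lambda_i+n-d_i)+2\sum_{i_0<i\le y}d_i(H_{i-1}-H_i)-O(1). \tag{5.3}$$

*Proof.* We construct states $(k_i,Z_i)$ for $i=Y,Y-1,\dots,i_0$, starting from $k_Y=0$ and $Z_Y=I_Y$. During the construction, labels are only refined and $k$ only increases. Put $d_i=n-k_i$. The bounds on $d_i$ then follow from Lemma 5.1. Define
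$$L_i=h(Q_i\mid Z_i)+\mu_{\bar i},\qquad T_i=h(Q_i,Z_i)+\mu_{\bar i}.$$
These measure the mass attached to one label and the sum of this mass over all labels. We shall arrange that
$$L_{i-1}+d_iT_{i-1}\le L_i+d_iT_i-\tfrac12k_i\mathbf 1_{i>y}+\epsilon_i,\qquad\sum_i\epsilon_i=O(1). \tag{5.4}$$

An *idle step* sets $Z_{i-1}=(Z_i,I_{i-1})$. It gives $L_{i-1}\le L_i$ and $T_{i-1}\le T_i+1$. For $i\le y$ this is immediate, and for $i>y$ it follows from Lemma 3.1. Thus an idle step costs $O(1)$ in (5.4). We use one whenever $i>y$ and $i-1$ is wide, which happens $O(1)$ times. Otherwise we proceed as follows, writing $Z,Q,k,d$ for $Z_i,Q_i,k_i,d_i$.

*Step 1: refine the label.* For a set $E$ of values of $P_0$, let $\nu(E)=\mathbb P(\Omega\cap\{P_0\in E\})$, and let $\mathcal N(E)$ be the number of values of $Q$ on this event. Put
$$\vartheta=\frac d{d+1}-\frac1N.$$
From each fibre $E_0$ of $Z$, successively remove sets $E$ that minimize $\mathcal N(E)/\nu(E)^\vartheta$ among the remaining subsets of positive measure. Stop when at least half of $\nu(E_0)$ has been removed. Each removed set satisfies
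$$\mathcal N(E)\le2\mathcal N(E_0)\big(\nu(E)/\nu(E_0)\big)^\vartheta.$$

By pigeonholing, restrict $\Omega$ to the removed sets with $\nu(E)/\nu(E_0)=K^{-b+o(1)}$, for one $b\ge0$. Let the new label $Z'$ be the set $E$ containing $P_0$. Each fibre contains at most $K^{b+o(1)}$ such sets. Hence
$$h(Z')\ge h(Z)+b,\qquad h(Q,Z')\le h(Q,Z)+(1-\vartheta)b.$$
Replacing $Z$ by $Z'$ therefore increases
$$L+dT=(d+1)\big(h(Q,Z)+\mu_{\bar i}\big)-h(Z)$$
by at most $(d+1)b/N$. Over the whole construction, the numbers $b$ sum to at most $h(P_0)\le(n+1)N$. So the total cost of Step 1 is $O(1)$.

*Step 2: find a wall.* Fix one of the sets $E$, and keep $\nu$ and $\mathcal N$ as in Step 1. Let $\pi$ be the orthogonal projection onto $\{e_1,\dots,e_k\}^\perp$, which has dimension $d+1$. Put $w=K^{\bar i/2+1}$. By (3.2), for each value of $Q$ the points $\pi z$ lie within $w$ of one line.

By polynomial partitioning for finite weighted sets [GK], for each $D$ there is a nonzero polynomial of degree at most $D$ on this space such that every component of the complement of its zero set carries at most a fraction $CD^{-d-1}$ of $\nu(E)$.

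Let $E_j$ be the part of $E$ for which $\pi z$ lies in the $j$-th component, at distance more than $w$ from the zero set. A line meets at most $D+1$ components, so $\sum_j\mathcal N(E_j)\le(D+1)\mathcal N(E)$. If the $E_j$ carried half of $\nu(E)$, the minimality of $E$ would give
$$D+1\ge\sum_{\nu(E_j)>0}\big(\nu(E_j)/\nu(E)\big)^\vartheta\gtrsim D^{(d+1)(1-\vartheta)}=D^{1+(d+1)/N}.$$
This is false for a large $D=D(n,N)$.

So half of $E$ lies within $w$ of the zero set. Apply Lemma 4.1 and compose with $\pi$. We obtain a unit vector $e_{k+1}\perp e_1,\dots,e_k$ and an $e_{k+1}$-flat function $\Phi_{k+1}$ of bounded complexity such that $|\Phi_{k+1}(z)|\le2w$ on a fixed fraction of $E$. Both depend only on $Z'$. Restrict $\Omega$ to these fractions before regularizing the new variables.

*Step 3: transverse or tangent.* Apply Lemma 4.2 to $\Phi_{k+1}$, with $\ell=\ell_{P_{\bar i}}$ and $\rho=K^{i-1}$. Its hypothesis $|\Phi_{k+1}(\ell(t_0),t_0)|\le4w$ holds at $t_0=t_{P_0}$. The set $\mathcal E$ depends only on $(Q,Z')$. After losing at most half of $\Omega$, one of the following cases holds throughout $\Omega$.

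*Case 1: $t_{P_0}\in\mathcal E$.* Then $h(I_{i-1}\mid Q,Z')=0$. If $i\le y$, put $Z_{i-1}=(Z',I_{i-1})$. Neither $L$ nor $T$ increases.

If $i>y$, put $Z_{i-1}=(Z',I_{i-1},G)$, with $G$ defined from $\Phi_1,\dots,\Phi_k$ as in Lemma 5.2. That lemma shows that $L$ decreases by at least $k/2$. Together with Lemma 3.1, it also gives
$$T_{i-1}=h(P_{i-1},Z')+\mu_{i-1}\le h(P_i,Z',I_{i-1})+\mu_i=h(Q,Z')+\mu_i.$$
So $T$ does not increase. In both situations (5.4) holds with only the cost of Step 1.

*Case 2: $t_{P_0}\notin\mathcal E$.* If $i-5\le i_0$, finish with idle steps. Otherwise, Lemma 4.2 and (3.2) give
$$|\nabla\Phi_{k+1}\cdot\mathbf v|\le K^2\theta_i+CK^{-\bar i/2}\le\theta_{i-5}$$
at the smooth points within distance $1$ of $\{z+s\mathbf v:|s|\le K^{i-5}\}$. Make five idle steps, and adjoin $\Phi_{k+1}$ to the state at level $i-5$. By Lemma 5.1, $k$ never exceeds $n$. So Case 2 occurs at most $n+1$ times, and (5.4) is proved.

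*Summation.* Lemma 3.1 with $W=I_Y$ gives $L_Y\le h(P_N)+\mu_N\le0$. Labels are functions of $P_0$, so (3.6) gives $L_{i_0}\ge\mu_0+\frac12(ny-F_y)$. Summing (5.4), we obtain
$$-2\mu_0\ge ny-F_y+\sum_{y<i\le Y}(n-d_i)+2\sum_{i_0<i\le Y}d_i(T_{i-1}-T_i)-O(1).$$
Since $d_i$ is nondecreasing, we can write $\{i:d_i\ge j\}=(t_j,Y]$. The last sum is then $\sum_{j=1}^n(T_{t_j}-T_Y)$.

Put $\tilde T_i=\alpha_i$ for $i\ge y$, and $\tilde T_i=\alpha_y+H_i$ for $i\le y$. By (3.4),
$$T_i\ge h(Q_i)+\mu_{\bar i}\ge\tilde T_i-2,\qquad T_Y\le\tilde T_Y.$$
We may therefore replace $T$ by $\tilde T$ at a cost $O(1)$. This gives (5.3). ∎

## 6. Proof of Theorem 3

We have $s_0+\mu_0=\lambda_N+\alpha_N\le\lambda_Y$. So (2.2) will follow from
$$-2\mu_0+\beta Y-\kappa\lambda_Y+2c\gamma'\ge-O(1). \tag{6.1}$$

Put $n'=n+\beta$ and $\omega=\lambda_y-F_y-2\gamma'$. By (3.7), $\omega\le\zeta_y$. For $1\le j\le n$ let
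$$y_j=\max\{i\le y:m_i<j\},\qquad l_j=\lceil(y+y_j)/2\rceil.$$
If $l_j<i\le y$, then $2i-y>y_j$, so $d_i\ge j$. Hence the last sum in (5.3) is at least $\sum_jH_{l_j}$.

Use $\kappa=n'+c$ and $\Delta\lambda_i+\Delta\zeta_i=1$. By (5.3), the left side of (6.1) is at least $\Sigma_1+\Sigma_2-O(1)$, where
$$\Sigma_1=\sum_{y<i\le Y}\big((d_i-c)\Delta\lambda_i+(n'-d_i)\Delta\zeta_i\big),$$
$$\Sigma_2=n'\zeta_y-(c+1)F_y-c\omega+2\sum_{j=1}^nH_{l_j}.$$

**Levels above $y$.** Since $g(d_i)\ge0$ and $d_i\le n$, we have $n'-d_i\ge d_i(c-d_i)_+$. Also $d_i\ge m_i$ and $\Delta\zeta_i\ge0$. Therefore
$$\Sigma_1\ge\sum_{y<i\le Y}(d_i-c)_+\Delta\lambda_i+\sum_{y<i\le Y}(c-d_i)_+(\Delta F_i-\Delta\lambda_i).$$
In the first sum the weights are nondecreasing, and the tail sums of $\Delta\lambda_i$ are nonnegative by the choice of $Y$. In the second the weights are nonincreasing, and the initial sums of $\Delta F_i-\Delta\lambda_i$ are nonnegative by the choice of $y$. Summation by parts gives $\Sigma_1\ge0$.

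**Levels below $y$.** We claim that
$$2H_{l_j}\ge F_y-F_{y_j}+2(\omega-\zeta_{y_j})_+-O(1). \tag{6.2}$$
Write $a=y_j$ and $l=l_j$. By (3.7),
$$2l-y\le a+1=\lambda_a+\zeta_a+1\le F_a+2\zeta_a+2\gamma'+1.$$
Thus (3.8) gives $2H_l\ge F_y-F_a+2(\omega-\zeta_a)-1$.

It remains to show $2H_l\ge F_y-F_a-O(1)$. Put $m=m_l$. By the choice of $y$,
$$\lambda_y-\lambda_l\ge F_y-F_l\ge m(\zeta_y-\zeta_l).$$
Consequently
$$\lambda_y-\lambda_l\ge\frac m{m+1}(y-l)\ge\frac m{m+1}(l-a)-1.$$
The number $\frac m{m+1}(l-a)$ is a convex combination of $\lambda_l-\lambda_a$ and $m(\zeta_l-\zeta_a)$, and the latter is at least $F_l-F_a$. Hence
$$2(\lambda_y-\lambda_l)+1\ge\min\{\lambda_y-\lambda_a,\ \lambda_y-\lambda_l+F_l-F_a\}\ge F_y-F_a,$$
again by the choice of $y$. With (3.9), this proves (6.2).

Finally, put $\zeta_i'=\min(\zeta_i,\omega_+)$. Then $0\le\Delta\zeta_i'\le\Delta\zeta_i$ and $\zeta_y'=\omega_+$. For $i\le y$ we have $i>y_j$ exactly when $m_i\ge j$. Therefore
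$$\sum_j(F_y-F_{y_j})=\sum_{i=1}^ym_i^2\Delta\zeta_i,\qquad\sum_j(\omega-\zeta_{y_j})_+=\sum_{i=1}^ym_i\Delta\zeta_i'.$$
Since $g(m+1)-g(m)=2m-c$, (6.2) yields
$$\begin{aligned}\Sigma_2+O(1)&\ge\sum_{i=1}^y\big(g(m_i)\Delta\zeta_i+(2m_i-c)\Delta\zeta_i'\big)\\&=\sum_{i=1}^y\big(g(m_i)(\Delta\zeta_i-\Delta\zeta_i')+g(m_i+1)\Delta\zeta_i'\big)\ge0.\end{aligned}$$
This proves (6.1), hence (2.2), and Theorem 3 follows. ∎

By parabolic rescaling, Theorem 3 holds for frequencies in any fixed ball.

## 7. Proofs of Theorems 1 and 2

Take $\beta=0$ and $c=\kappa_n-n$. Then $g(k)=k(k+n/k-c-1)\ge0$ for all integers $k\ge1$, so Theorem 3 applies with $p=p_*$. Define $r_*$ by
$$\frac1{r_*}=\frac1{p_*}-\frac{2c}{\kappa_np_*}=\frac{2n-\kappa_n}{2(\kappa_n+2)}.$$
The pair $(p_*,r_*)$ lies on the critical line. Since $n<\kappa_n<2n$, we have $p_*<r_*<\infty$.

For a unit vector $e\in\mathbb R^{n+1}$, let $\|\cdot\|_{p,r;e}$ denote the $L^r$ norm along lines parallel to $e$, followed by the $L^p$ norm over $e^\perp$. The next proof uses a form of Tao's $\varepsilon$-removal [T1]. Uniformity in the direction is also used in [L].

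**Proposition 7.1.** *If $p>p_*$, $r_*<r\le\infty$ and $\hat f$ is supported in a fixed ball, then $\|Uf\|_{p,r;e}\lesssim\|f\|_2$, uniformly in $e$.*

*Proof.* Let $X$ be a $1$-separated set of $M$ points satisfying the ball condition at all radii $\rho\ge1$. Let $\mathcal Tf=(U\psi(D)f)|_X$, where $\psi\in C_c^\infty$ equals $1$ on the given ball. By stationary phase, the entries of $\mathcal T\mathcal T^*$ are $O((1+|z-z'|)^{-n/2})$.

Join two points of $X$ if their distance is at most $M$. The components of this graph have diameter at most $M^2$. The entries linking different components form a matrix of norm $O(1)$, by Schur's test. Theorem 3 and Hölder's inequality on each component therefore give
$$\|\mathcal T\|_{L^2\to\ell^2}\lesssim_\varepsilon M^{1/2-1/p_*+\varepsilon}\Gamma^{1/p_*-1/r_*}.$$

Let $\|f\|_2=1$, and tile $\mathbb R^{n+1}$ by unit cubes arranged in columns parallel to $e$. For dyadic $a\lesssim1$, consider the cubes on which $\sup|Uf|\sim a$. There are finitely many, by the Strichartz estimate. For dyadic $\Gamma\ge1$, let $A$ be the number of columns containing about $\Gamma$ of them.

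Choose a maximum point in each of these cubes, and pass to a $1$-separated subset of comparable size. The last estimate, with $M\sim A\Gamma$, gives
$$aA^{1/p_*-\varepsilon}\Gamma^{1/r_*-\varepsilon}\lesssim1.$$
For small $\varepsilon,\delta>0$, raising this to the power $1-\delta$ gives $aA^{1/p}\Gamma^{1/r}\lesssim(a/\Gamma)^\delta$. Sum over $a$ and $\Gamma$. ∎

### Proof of Theorem 1

Necessity was explained in §1. For sufficiency, we may assume that $\hat f$ is supported where $|\xi|\sim1$. Indeed, the dyadic pieces of $Uf$ have lacunary time frequencies, so Littlewood–Paley theory in $t$, Minkowski's inequality and scaling recover (1.1).

By Bernstein's inequalities in $t$ and $x$, it suffices to treat the critical line. There the range $p\ge2(n+2)/n$ is classical: it follows from the Stein–Tomas theorem and Vega's estimate for $r=2$ (see [LRV, LMY]). So fix a critical pair with $p_*<p<2(n+2)/n$. We follow the bilinear method of [LRV].

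Tao's theorem [T2] states that $\|Uf_1\,Uf_2\|_{L^{q/2}(\mathbb R^{n+1})}\lesssim\|f_1\|_2\|f_2\|_2$ for $q>q_0=2(n+3)/(n+1)$, when the Fourier supports are bounded and separated by a distance $\sim1$. Combining this with Proposition 7.1 by Hölder's inequality gives
$$\|Uf_1\,Uf_2\|_{\tilde p/2,\tilde r/2;e}\lesssim\|f_1\|_2\|f_2\|_2,$$
uniformly in $e$, whenever $(1/\tilde p,1/\tilde r)$ lies in the open triangle with vertices $(0,0)$, $(1/p_*,1/r_*)$ and $(1/q_0,1/q_0)$. This triangle contains $(1/p,1/r)$, because $q_0<2(n+2)/n$.

Let $\tau,\tau'$ be cubes of side $2^{-j}\lesssim1$, at distance $\sim2^{-j}$, that meet the annulus. Let $\xi_0\in\tau$ be a point of the annulus. The rescaling
$$(x,t)\mapsto(2^{-j}(x-t\xi_0),2^{-2j}t)$$
has determinant $2^{-(n+2)j}$ and sends $(0,1)$ to a vector of length $\sim2^{-j}$. Hence, with $\hat f_\tau=1_\tau\hat f$,
$$\|Uf_\tau\,Uf_{\tau'}\|_{L^{\tilde p/2}_xL^{\tilde r/2}_t}\lesssim2^{2j(\frac{n+1}{\tilde p}+\frac1{\tilde r}-\frac n2)}\|\hat f_\tau\|_2\|\hat f_{\tau'}\|_2.$$
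Interpolate with the trivial bound $\|Uf_\tau\,Uf_{\tau'}\|_\infty\le\|\hat f_\tau\|_1\|\hat f_{\tau'}\|_1$. For some $a<2$ we obtain
$$\|Uf_\tau\,Uf_{\tau'}\|_{L^{p/2}_xL^{r/2}_t}\lesssim|\tau|^{1-2/a}\|\hat f_\tau\|_a\|\hat f_{\tau'}\|_a. \tag{7.1}$$

Take a Whitney decomposition $(Uf)^2=\sum_j\sum_{\tau\sim\tau'}Uf_\tau\,Uf_{\tau'}$. For fixed $j$, the products have $x$-Fourier supports in the cubes $\tau+\tau'$, whose doubles have bounded overlap. Consider the operator that applies the corresponding smooth projections to a sequence of functions and then sums. It is bounded from $\ell^2(L^2)$ to $L^2$, and from $\ell^1$ of any mixed Lebesgue space to that space.

Since $1<p/2,\,r/2<\infty$, interpolation gives an $\ell^b$ bound in $L_x^{p/2}L_t^{r/2}$ for some $b>1$. With (7.1), this yields
$$\|Uf\|_{L^p_xL^r_t}^2\lesssim\sum_j\|\hat f\|_{(j)}^2,\qquad\|u\|_{(j)}:=2^{nj(1/a-1/2)}\Big(\sum_{\tau\text{ of side }2^{-j}}\|u\|_{L^a(\tau)}^{2b}\Big)^{1/2b}.$$

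By decreasing rearrangement, $|\hat f|\le\sum_{k\in\mathbb Z}c_k2^{nk/2}1_{E_k}$ with $|E_k|\le2^{-nk}$ and $\sum c_k^2\lesssim\|f\|_2^2$. Also
$$\sum_\tau|E_k\cap\tau|^{2b/a}\le2^{-nk}\min(2^{-nk},2^{-nj})^{2b/a-1}.$$
Since $a<2$ and $b>1$, it follows that $\|2^{nk/2}1_{E_k}\|_{(j)}\le2^{-\delta|j-k|}$ for some $\delta>0$. Young's inequality gives $\sum_j\|\hat f\|_{(j)}^2\lesssim\|f\|_2^2$. ∎

### Proof of Theorem 2

For $p>p_*$, use Proposition 7.1 with $r=\infty$. Let $2<p\le p_*$, write $p=2+4/\kappa$, and put
$$\beta=2(\kappa+2)\max_{1\le k\le n+1}\sigma_k(p)\ge0,\qquad c=\kappa-n-\beta.$$
Then $g(0)>0$, and
$$g(k)=(k+1)\big(\beta-2(\kappa+2)\sigma_k(p)\big)\ge0\qquad(1\le k\le n+1).$$
For a maximizing $k$ we have $c=k-2+(\kappa+2)/(k+1)\ge0$.

Over each unit cube meeting $B(0,R)$, choose a point where $|Uf|$ is largest for $0\le t\le R$. These points split into $O(1)$ sets to which Theorem 3 applies with $\Gamma\sim1$. We obtain (1.3) for every
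$$\sigma>\frac\beta{\kappa p}=\max_{1\le k\le n+1}\sigma_k(p).$$

Define $p^\circ$ by $\frac12-\frac1{p^\circ}=\frac1{(n+1)(n+2)}$. For $p\ge p^\circ$ we have $\sigma_{n+1}(p)\le\sigma_n(p)$, so the theorem follows in this range. At $p^\circ$ the maximum equals $\sigma_n(p^\circ)$. For $2\le p<p^\circ$, Hölder's inequality on $B(0,R)$ gives the threshold
$$\sigma_n(p^\circ)+n\Big(\frac1p-\frac1{p^\circ}\Big)=\sigma_n(p).\qquad∎$$

## References

[BD] J. Bourgain, C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[CMW] Z. Cao, C. Miao, M. Wang, *$L^p$-estimate of Schrödinger maximal function in higher dimensions*, J. Funct. Anal. 281 (2021).

[CT] Y. Chen, Y. Tang, *Sharp variational estimates for Schrödinger equation in higher dimensions*, arXiv:2611.32827.

[DGL] X. Du, L. Guth, X. Li, *A sharp Schrödinger maximal estimate in $\mathbb R^2$*, Ann. of Math. 186 (2017).

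[DKWZ] X. Du, J. Kim, H. Wang, R. Zhang, *Lower bounds for estimates of the Schrödinger maximal function*, Math. Res. Lett. 27 (2020).

[DL] X. Du, J. Li, *$L^p$ estimates of the maximal Schrödinger operator in $\mathbb R^n$*, J. Funct. Anal. 288 (2025).

[DLWZ] X. Du, J. Li, H. Wang, R. Zhang, *$L^p$ weighted Fourier restriction estimates*, arXiv:2404.10951.

[DZ] X. Du, R. Zhang, *Sharp $L^2$ estimates of the Schrödinger maximal function in higher dimensions*, Ann. of Math. 189 (2019).

[G] L. Guth, *Restriction estimates using polynomial partitioning II*, Acta Math. 221 (2018).

[GIOW] L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

[GK] L. Guth, N. H. Katz, *On the Erdős distinct distances problem in the plane*, Ann. of Math. 181 (2015).

[HR] J. Hickman, K. M. Rogers, *Improved Fourier restriction estimates in higher dimensions*, Camb. J. Math. 7 (2019).

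[KP] K. Kurdyka, A. Parusiński, *Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture*, Adv. Stud. Pure Math. 43 (2006), 137–177.

[KPV] C. Kenig, G. Ponce, L. Vega, *Oscillatory integrals and regularity of dispersive equations*, Indiana Univ. Math. J. 40 (1991).

[L] Z. Lin, *Reversed mixed-norm space-time estimates for the Schrödinger evolution*, arXiv:2612.04030.

[LMY] J. Li, C. Miao, A. Yu, *The space-time estimates for the Schrödinger equation*, arXiv:2402.13539.

[LRV] S. Lee, K. M. Rogers, A. Vargas, *An endpoint space-time estimate for the Schrödinger equation*, Adv. Math. 226 (2011).

[P] F. Planchon, *Dispersive estimates and the 2D cubic NLS equation*, J. Anal. Math. 86 (2002).

[T1] T. Tao, *The Bochner–Riesz conjecture implies the restriction conjecture*, Duke Math. J. 96 (1999).

[T2] T. Tao, *A sharp bilinear restriction estimate for paraboloids*, Geom. Funct. Anal. 13 (2003).

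[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.
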